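\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Circular Planar Spin Systems with Hidden Interiors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of finding the interactions of a spin system from the joint law of its boundary spins. For every number $q\ge2$ of states, we determine the circular planar graphs on which this can be done, both for the Potts model and for arbitrary nondegenerate interactions and fields. They are the critical graphs, just as for resistors. When $q\ge3$, a generic boundary law also singles out the graph among all critical graphs, which is false for resistors and for the Ising model. The proof adapts Johnson's method for nonlinear resistors, with ranks of matrices in place of harmonic continuation. As applications, we recover spin systems on boxes in $\mathbb Z^d$ from four of their faces, and planar tensor networks from their boundary tensors.
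\end{abstract}

\section{Introduction}
Place a spin with $q$ possible states at each vertex of a finite graph, and let neighboring spins interact. Suppose that we can watch only the spins at certain boundary vertices. Repeated observation reveals their joint distribution, the \emph{boundary law}, which plays the part that the response matrix plays for a network of resistors.

The boundary law cannot see what the states of an interior spin are called, so these may be permuted freely. The inverse problem asks whether anything else is lost. This is Calder\'on's problem for a lattice model. In statistics, it is the question of whether a Markov random field with latent variables is identifiable.

For resistors on a graph drawn in a disk, \cite{CIM} and \cite{CGV} showed that recovery is possible exactly when the medial graph is critical. Galashin and Pylyavskyy \cite{GP} solved the problem for the ferromagnetic Ising model in zero field. For general interactions, Chang \cite{Chang} solved it on trees. Other results on latent variables rely on conditionally independent observations \cite{AMR} or on locally tree-like graphs \cite{AV}. To our knowledge, the problem has remained open for the Potts model with $q\ge3$, and for the Ising model in a field, even on a square grid observed along its perimeter. These models lack the determinantal formulas and the Y-$\Delta$ invariance on which the planar theory was built.

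Johnson \cite{Johnson} met the same obstacle for nonlinear resistors. His idea was to keep just one property of the equation at a crossing of the medial graph: the values on any three of the four surrounding cells fix the value on the fourth. The spread of information is then governed by the geodesics alone, and the network can be stripped one boundary crossing at a time. We follow this plan, replacing bijections by invertible matrices. His count of the free values on a convex set becomes a formula for the rank of a matrix built from the boundary law. A comparison of three such ranks isolates a single crossing.

Our main result, stated in \S\ref{sec:medial}, is that for each $q\ge2$ the recoverable circular planar graphs are exactly the critical ones. On a critical graph the conclusion holds for \emph{every} system whose interaction matrices are positive and invertible, at any temperature. In \S\ref{sec:lenses} we show that criticality is necessary already for the ferromagnetic Potts model, and in \S\ref{sec:triangles}--\ref{sec:recovery} we show that it is sufficient. In \S\ref{sec:graph} we recover the graph itself. Section~\ref{sec:applications} treats lattices of any dimension and tensor networks.

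Several ingredients have earlier sources. The combinatorics of lenses and boundary triangles comes from \cite{CandM} and \cite{Johnson}, and \S\ref{sec:lenses} uses Baxter's $Z$-invariance \cite{Baxter}. Our condition on a crossing is a form of Jones's biinvertibility \cite{Jones}. Formulas relating ranks to minimal cuts are familiar for tensor networks \cite{Cui,HaPPY}, and removing gates along a light cone was used in \cite{FGZ} to learn shallow random circuits.

\tableofcontents

\section{The Inverse Problem}
A \emph{graph with boundary} $\Gamma$ is a finite connected simple graph with a nonempty set $\partial\Gamma$ of boundary vertices. It is \emph{circular planar} if it is given with an embedding in a disk that meets the bounding circle exactly in $\partial\Gamma$. Write $[q]=\{1,\dots,q\}$.

\begin{definition}
A \emph{$q$-state spin system} on $\Gamma$ consists of a positive function $f_v$ on $[q]$ for each vertex $v$, and an invertible $q\times q$ matrix $W_e$ with positive entries for each edge $e$, oriented arbitrarily. An assignment $\sigma$ of states to the vertices has weight
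\[ w(\sigma)=\prod_v f_v(\sigma_v)\prod_{e=uv}W_e(\sigma_u,\sigma_v). \]
The \emph{boundary law} is the marginal on $\partial\Gamma$ of the probability measure proportional to $w$. A \emph{Potts system} has $f_v=1$ and $W_e(s,t)=1+c_e\delta_{st}$, with \emph{couplings} $c_e>0$.
\end{definition}

\begin{definition}
Two spin systems on $\Gamma$ are \emph{equivalent} if their weights satisfy $w'(\sigma)=\kappa\,w(\pi\sigma)$, where $\kappa$ is constant and $\pi$ applies a permutation $\pi_v$ of $[q]$ at each interior vertex. The graph is \emph{strongly $q$-recoverable} if spin systems with the same boundary law are always equivalent. It is \emph{weakly $q$-recoverable} if Potts systems with the same boundary law always have the same couplings.
\end{definition}

Take two equivalent systems and freeze all spins except those at the ends of $e=uv$. Putting $\pi_v=\mathrm{id}$ at boundary vertices, we find
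\begin{equation}\label{eq:edge}
W'_e(s,t)=\lambda(s)\mu(t)\,W_e(\pi_us,\pi_vt)
\end{equation}
for some positive functions $\lambda,\mu$. So equivalence preserves the largest cross-ratio $W_e(s,t)W_e(s',t')/(W_e(s,t')W_e(s',t))$. For a Potts system this is $(1+c_e)^2$. Hence strong recoverability implies weak recoverability.

\section{Medial Graphs and Face Models}\label{sec:medial}
A \emph{medial graph} $M$ is a disk containing finitely many curves in general position, called \emph{geodesics}. Each is closed or has both ends on the bounding circle. The crossings cut the geodesics into \emph{segments}, the geodesics cut the disk into \emph{cells}, and their ends cut the circle into \emph{arcs}. A cell may contain several arcs, and it is \emph{hidden} if it contains none. We always assume that there is at least one geodesic, and that the cells are colored black and white, with opposite colors across each segment.

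A circular planar graph has a medial graph with a crossing on each edge, a black cell around each vertex, and a white cell in each face \cite[\S6]{Johnson}. The boundary vertices correspond to the black arcs.

\begin{definition}
A medial graph is \emph{critical} if no geodesic is closed or crosses itself, and any two geodesics cross at most once. Its \emph{pairing} records which ends belong to the same geodesic. A circular planar graph is critical if its medial graph is.
\end{definition}

A \emph{Y-$\Delta$ motion} pushes one side of a hidden triangular cell across the opposite crossing. We use the following fact from \cite{CIM,CGV}: two critical medial graphs with the same pairing are related by Y-$\Delta$ motions.

\begin{theorem}\label{thm:main}
Let $q\ge2$ and let $\Gamma$ be circular planar. The following are equivalent:
\begin{itemize}
\item $\Gamma$ is strongly $q$-recoverable.
\item $\Gamma$ is weakly $q$-recoverable.
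\item $\Gamma$ is critical.
\end{itemize}
\end{theorem}

To treat the two colors alike, we put spins on all the cells. In a critical medial graph, the four cells at a crossing are distinct.

\begin{definition}
Let $M$ be critical, and let $q_b,q_w\ge1$. Each black cell takes a state in $[q_b]$, and each white cell a state in $[q_w]$. A \emph{face model} on $M$ consists of the following complex-valued functions:
\begin{itemize}
\item For each segment $e$, a nowhere zero function $K_e$ of the states of the two adjacent cells.
\item For each crossing $v$, a function $W_v$ of the states of the four surrounding cells. Whenever the states of either pair of opposite cells are fixed, $W_v$ must be an invertible matrix in the states of the other pair.
\end{itemize}
The \emph{weight} $w(\sigma)$ of an assignment of states to the cells is the product of all these functions. If $\tau$ assigns a state to each arc, the \emph{boundary function} $Z(\tau)$ is the sum of $w(\sigma)$ over all $\sigma$ that agree with $\tau$ on every arc.
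\end{definition}

A spin system is a face model with $q_b=q$ and $q_w=1$. Each $f_v$ is placed on one segment bordering the cell of $v$, and the two conditions at a crossing say that $W_e$ is invertible and has no zero entry. At the other extreme, take a nonlinear resistor of \cite{Johnson} with values in a finite abelian group. The indicator function of its equation is an admissible $W_v$, because the matrices in question are permutation matrices.

\begin{theorem}\label{thm:face}
Suppose that two face models on the same critical medial graph, with the same $q_b$ and $q_w$, have the same boundary function. Then $w'(\sigma)=w(\pi\sigma)$, where $\pi$ applies a permutation of the states at each hidden cell.
\end{theorem}

A constant can be absorbed into any $K_e$, so Theorem~\ref{thm:face} implies that critical graphs are strongly recoverable. We prove it in \S\ref{sec:recovery}, after disposing of the other direction.

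\section{Lenses and the Star-Triangle Relation}\label{sec:lenses}
Throughout this section all interactions are of Potts type. Put
\[
S(\theta)=\begin{cases}
\sin\eta\theta,\quad 2\cos\eta=\sqrt q,\ 0<\eta<\pi/2,& q=2,3,\\
\theta,&q=4,\\
\sinh\eta\theta,\quad 2\cosh\eta=\sqrt q,\ \eta>0,&q>4,
\end{cases}
\qquad c(\theta)=\sqrt q\,\frac{S(\theta)}{S(1-\theta)}.
\]
For $0<\theta<1$, we say that a crossing with coupling $c(\theta)>0$ has \emph{angle} $\theta$ at its white corners and $1-\theta$ at its black corners.

\begin{lemma}[Baxter \cite{Baxter}]\label{lem:baxter}
Let the geodesics of a critical medial graph be oriented and numbered so that, going around the circle, one meets the starting points of $1,\dots,m$ in order and then all the other ends. Fix $0<\varphi_1<\dots<\varphi_m<1$. Where $i<j$ cross, give angle $\varphi_j-\varphi_i$ to the corner between their outgoing halves. Then, up to a constant factor, the boundary function depends only on the $\varphi_i$, the pairing, and the colors of the arcs.
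\end{lemma}
\begin{proof}
It suffices to check one Y-$\Delta$ motion. A triangle formed by $i<j<k$ has angles $\varphi_j-\varphi_i$, $\varphi_k-\varphi_j$ and $1-(\varphi_k-\varphi_i)$, both before and after the motion. Call them $\theta_1,\theta_2,\theta_3$. They add up to $1$, so by the addition formulas the numbers $c_i=c(\theta_i)$ satisfy
\[ c_1c_2c_3+c_1c_2+c_1c_3+c_2c_3=q. \]
The white triangle is a $\Delta$ with couplings $c_i$, and its weight is
\[ 1+c_1\delta_{23}+c_2\delta_{13}+c_3\delta_{12}+q\,\delta_{123}, \]
where each $\delta$ indicates equality of the listed spins. The black triangle is a Y with couplings $y_i=c(1-\theta_i)=q/c_i$. Summing over its center gives
\[ (q+y_1+y_2+y_3)+y_2y_3\delta_{23}+y_1y_3\delta_{13}+y_1y_2\delta_{12}+y_1y_2y_3\delta_{123}, \]
which is $q^2/(c_1c_2c_3)$ times the first expression.
\end{proof}

\begin{theorem}\label{thm:necessary}
A circular planar graph that is not critical is not weakly $q$-recoverable.
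\end{theorem}
\begin{proof}
A closed geodesic without crossings would come from an isolated interior vertex, and a simple closed geodesic meets every other geodesic an even number of times. So some geodesic crosses itself, or two geodesics cross more than once. By \cite[\S7]{Johnson}, there is then a \emph{sharp lens}: a disk bounded by one or two pieces of geodesic, its \emph{sides}, which meet at one or two crossings, its \emph{poles}, and which contains only one of the four corners at each pole.

Choose such a lens with as few cells as possible. No piece of geodesic inside it crosses itself, crosses another piece twice, or has both ends on one side, since each of these would give a smaller sharp lens. As above, no piece is closed.

If there is one pole, the lens is therefore a single cell. This cell is an interior vertex of degree one, since $\Gamma$ has no loops. Summing over its spin gives the constant $q+c_e$, so $c_e$ cannot be recovered.

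Suppose there are two poles, left and right. Every piece inside runs from the lower side to the upper side. Thicken the lens slightly and cut off both poles. What remains is a critical medial graph, which we call the ladder. Form $P_1$ from the ladder by crossing its two sides at the left end, and $P_2$ by crossing them at the right end. These are critical and have the same pairing. Orient the sides from left to right and the other geodesics upward. Lemma~\ref{lem:baxter} gives positive couplings on $P_1$ and $P_2$ with proportional boundary functions.

Put coupling $1$ on every edge of $\Gamma$ outside the ladder, including the two poles. Replace the ladder by $P_1$ or by $P_2$. The two resulting systems have the same boundary law. In each, the extra crossing is in series or in parallel with a pole. Couplings $c,c'$ in series act as the single coupling $cc'/(q+c+c')$, and in parallel as $c+c'+cc'$. After merging we get two Potts systems on $\Gamma$ with the same boundary law. The left pole has coupling $1$ in the second, and a different coupling in the first.
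\end{proof}

\section{Boundary Digons and Triangles}\label{sec:triangles}
From here on, all medial graphs are critical.

\begin{definition}
A \emph{digon} is a cell bounded by one arc and one whole geodesic. A \emph{triangle} is a cell bounded by one arc and two segments that meet at a crossing, its \emph{apex}. In both cases the arc is the \emph{base}. A \emph{zone} is either a side of a geodesic without crossings, or one of the four wedges cut out by two crossing geodesics, provided that one of its two legs has no crossing apart from the apex of the wedge.
\end{definition}

The next lemma is taken from \cite[\S7]{Johnson}, which follows \cite{CandM}.

\begin{lemma}\label{lem:zone}
Every zone contains a digon or a triangle. So does each side of every geodesic.
\end{lemma}
\begin{proof}
If a geodesic has a crossing, its first crossing is the apex of a zone on each of its sides. So it suffices to show that a zone with more than one cell contains a smaller zone.

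Suppose a geodesic $k$ crosses a leg of the zone, and choose the crossing nearest the circle. Then $k$ can neither recross that leg nor cross the other one, so it ends on the circle inside the zone and cuts off a smaller zone. If no geodesic enters the zone, then some geodesic $k$ lies wholly inside it. Either a side of $k$, or one of the two wedges along the segment leading to its first crossing, is a smaller zone.
\end{proof}

Let $p,r$ be distinct arcs. Removing their interiors from the circle leaves two closed intervals $I$ and $J$, where $I$ runs counterclockwise from $p$ to $r$. A geodesic \emph{separates} $p$ from $r$ if it has an end in each. Let $d(p,r)$ be the number of such geodesics, and put $d(p,p)=0$.

\begin{lemma}\label{lem:peel}
If $M$ has a crossing, then one of $I,J$ contains both the base of a digon or triangle and an end of a geodesic that has a crossing. If moreover every geodesic separates $p$ from $r$, then $I$ contains the base of a triangle.
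\end{lemma}
\begin{proof}
If some geodesic with a crossing fails to separate $p$ from $r$, apply Lemma~\ref{lem:zone} to its side away from $p$ and $r$. Otherwise take a geodesic $g$ with a crossing, and follow it from its end in $I$ until it first crosses some $g'$. The wedge between the ends of $g$ and $g'$ in $I$ is a zone, and Lemma~\ref{lem:zone} applies again. If every geodesic separates, no digon has its base in $I$.
\end{proof}

Suppose $M$ has at least two geodesics and carries a face model. Given a digon or triangle, we \emph{peel} it off to get a smaller critical medial graph $M^\circ$, carrying a face model with weight $w^\circ$ and boundary function $Z^\circ$. In the formulas below, $s$ is the state of the base and $x,x'$ are the states of the two neighboring arcs.

For a digon, delete its geodesic and the weight $K$ of that geodesic. Three arcs merge into one, and
\begin{equation}\label{eq:digon}
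Z(\dots,x,s,x',\dots)=\delta_{xx'}\,K(x,s)\,Z^\circ(\dots,x,\dots).
\end{equation}

For a triangle, let $W$ be the product of the weights of its apex and its two segments. Discard these weights, and uncross the apex so that the triangle merges with the opposite cell. The two geodesics exchange their ends at the base and no longer cross. All other weights are kept. Writing $t$ for the state of the opposite cell,
\begin{equation}\label{eq:triangle}
Z(\dots,x,s,x',\dots)=\sum_tW(s,t\mid x,x')\,Z^\circ(\dots,x,t,x',\dots).
\end{equation}
For each $x,x'$, the matrix $W(\cdot,\cdot\mid x,x')$ is invertible. We abbreviate \eqref{eq:triangle} to $Z=WZ^\circ$.

Peeling lowers the total number of geodesics and crossings. The inductions below are on this number.

\section{The Flow of Information across a Cut}\label{sec:rank}
Let $Y$ be any function of the states of the arcs. Fix distinct arcs $p,r$ and give them states $s,u$. Then $Y$ becomes a matrix $Y^{su}(p,r)$, with rows indexed by the states of the arcs in $I$ and columns by those in $J$. Put
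\[ \rho_Y(p,r)=\sum_{s,u}\rank Y^{su}(p,r). \]
Let $q_0$ be the number of states of $p$, let $q_1$ be the number for the other color, and continue with $q_{i+2}=q_i$.

\begin{theorem}\label{thm:rank}
Let $Z$ be the boundary function of a face model, and let $d=d(p,r)$. Then $Z^{su}(p,r)$ has rank $q_1\cdots q_{d-1}$ if $d\ge1$, and rank $\delta_{su}$ if $d=0$. In particular,
\[ \rho_Z(p,r)=q_0q_1\cdots q_d. \]
\end{theorem}

When $q_b=q_w=q$ this is $q^{d+1}$. The exponent is Johnson's count of the free values on the convex closure of the two cells \cite[\S9]{Johnson}.

\begin{proof}
Suppose first that there are no crossings. The separating geodesics border a chain of cells $C_0,\dots,C_d$ leading from $p$ to $r$. Each of $C_1,\dots,C_{d-1}$ has arcs in both $I$ and $J$. Each cell outside the chain has all its arcs in $I$ or all in $J$.

If $d=0$ and $s\ne u$, the matrix is zero. Otherwise, discard the zero rows and columns that give two different states to one cell. What is left is block diagonal, with one block for each choice of states on $C_1,\dots,C_{d-1}$. Within a block, every $K_e$ depends only on the row or only on the column, and never vanishes. So each block has rank one, as required.

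If there is a crossing, peel off the digon or triangle given by Lemma~\ref{lem:peel}, say with base in $I$. This does not change $d$. For a triangle, \eqref{eq:triangle} shows that $Z^{su}$ is an invertible matrix times $(Z^\circ)^{su}$. For a digon, the base is not all of $I$, so $p$ and $r$ remain distinct arcs. By \eqref{eq:digon}, each row of $Z^{su}$ is a multiple of a row of $(Z^\circ)^{su}$, and each row of the latter occurs with a nonzero multiplier. In both cases the rank is unchanged.
\end{proof}

We now choose a cut that isolates one crossing. Call an arc $p$ \emph{open} if the geodesics $g,g'$ starting at its two endpoints are distinct and do not cross. The base of a triangle is open once the triangle has been peeled. Given an open arc $p$, let $r$ be an arc between the far ends of $g$ and $g'$, chosen so that $g$ has both ends in $I$ and $g'$ has both ends in $J$. Let $a\subset I$ and $a'\subset J$ be the neighbors of $p$. Moving from $p$ to $a$ makes $g$ separating and affects no other geodesic, and likewise for $a'$ and $g'$. Thus
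\begin{equation}\label{eq:three}
d(a,r)=d(a',r)=d(p,r)+1.
\end{equation}

\begin{lemma}\label{lem:oneX}
Let $Z$ be the boundary function of a face model, and take $p,r,a,a'$ as above. Let $X(s,t\mid x,x')$ be an arbitrary array, and form $XZ$ at $p$ as in \eqref{eq:triangle}. Write $X_{st}$ for the matrix $X(s,t\mid\cdot,\cdot)$. Then
\[ \rho_{XZ}(p,r)=\frac{\rho_Z(p,r)}{q_0}\sum_{s,t}\rank X_{st}. \]
\end{lemma}
\begin{proof}
Fix the state $u$ of $r$. For each state $t$ of $p$, let $N_{tu}=\rank Z^{tu}(p,r)$ and factor
\[ Z^{tu}(p,r)=L_tR_t \]
through a space of dimension $N_{tu}$. Let $L_{t,x}$ consist of the rows of $L_t$ in which $a$ has state $x$. Let $R_{t,x'}$ consist of the columns of $R_t$ in which $a'$ has state $x'$. Place the $L_{t,x}$ side by side, as $t$ varies, to form $L^x$. Stack the $R_{t,x'}$ to form $R^{x'}$.

Moving the cut from $p$ to $a$ turns $t$ into part of the column index, so
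\[ Z^{xu}(a,r)=L^x\,\diag_t(R_t). \]
By \eqref{eq:three} and Theorem~\ref{thm:rank}, the left side has rank $q_0\cdots q_{d-1}$, where $d=d(p,r)$. The same theorem shows that this number equals $\sum_tN_{tu}$, also when $d=0$. That is the number of columns of $L^x$, so $L^x$ is injective. Using $a'$ in the same way, $R^{x'}$ is surjective.

By the definition of $XZ$,
\begin{equation}\label{eq:factor}
(XZ)^{su}(p,r)=\diag_x(L^x)\,\Bigl(\bigoplus_tX_{st}\otimes\Id_{N_{tu}}\Bigr)\,\diag_{x'}(R^{x'}).
\end{equation}
The outer factors do not change the rank, which is therefore $\sum_tN_{tu}\rank X_{st}$. Finally sum over $s$ and $u$. By Theorem~\ref{thm:rank}, $\sum_uN_{tu}=\rho_Z(p,r)/q_0$ for every $t$.
\end{proof}

\section{Recovery}\label{sec:recovery}
\begin{lemma}\label{lem:gauge}
Let $Z_1,Z_2$ be boundary functions of face models on $M_1,M_2$, with the same colored arcs, numbers of states, and pairing. Suppose that $Z_2=XZ_1$ at an open arc $p$, where each matrix $X(\cdot,\cdot\mid x,x')$ is invertible. Then
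\[ X(s,t\mid x,x')=\delta_{\pi(s),t}\,\lambda(s,x)\,\mu(s,x') \]
for a permutation $\pi$ and nowhere zero functions $\lambda,\mu$. If the cell $C$ of $M_1$ containing $p$ has another arc, then $\pi$ is the identity. Consequently $Z_2$ is also the boundary function of a face model on $M_1$, obtained from the first by relabelling $C$ by $\pi$ and multiplying two segment weights by $\lambda$ and $\mu$.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:rank} gives $\rho_{Z_2}(p,r)=\rho_{Z_1}(p,r)$. So $\sum_{s,t}\rank X_{st}=q_0$ by Lemma~\ref{lem:oneX}. Invertibility for a single pair $x,x'$ gives a permutation $\pi$ such that all $q_0$ matrices $X_{s,\pi(s)}$ are nonzero. These must then have rank one, and all the other $X_{st}$ vanish. Invertibility for every $x,x'$ shows that $X_{s,\pi(s)}$ has no zero entry.

If $C$ has another arc $r'$, then $d(p,r')=0$. For $i=1,2$, the matrix $Z_i^{su}(p,r')$ is then nonzero exactly when $s=u$. This forces $\pi(s)=s$. In either case, relabelling $C$ affects no arc but $p$. The last claim follows, using the two segments that end at the endpoints of $p$.
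\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:face}]
If there are no crossings, no cell is hidden, and $Z$ determines $w$ directly. Otherwise Lemma~\ref{lem:zone} provides a digon or a triangle. Peel it off in both models.

For a digon, \eqref{eq:digon} gives
\[ K(x,s)Z^\circ(\dots,x,\dots)=K'(x,s)Z'^\circ(\dots,x,\dots). \]
By Theorem~\ref{thm:rank}, neither side vanishes identically for any fixed $x$. So $K(x,s)=f(x)K'(x,s)$ and $Z'^\circ=fZ^\circ$ for a nowhere zero function $f$. Absorb $f$ into a segment weight of the first model on $M^\circ$. By induction $w'^\circ(\sigma)=f(x)w^\circ(\pi\sigma)$, and multiplying by $K'$ gives $w'(\sigma)=w(\pi\sigma)$.

For a triangle, $WZ^\circ=W'Z'^\circ$. So $Z'^\circ=XZ^\circ$, where $X=(W')^{-1}W$ for each $x,x'$. Apply Lemma~\ref{lem:gauge}, with $C$ the cell opposite the triangle. It gives $\lambda$, $\mu$ and a permutation $\pi_C$, which is trivial unless $C$ is hidden in $M$. It also gives a face model on $M^\circ$ with boundary function $Z'^\circ$. By induction, applied to this model and to $w'^\circ$,
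\[ w'^\circ(\sigma)=\lambda(t,x)\,\mu(t,x')\,w^\circ(\pi\sigma),\qquad t=\sigma_C. \]
Here $\pi$ acts by $\pi_C$ at $C$ and by further permutations at the hidden cells of $M^\circ$. Meanwhile $W=W'X$ says that
\[ W(s,\pi_Ct\mid x,x')=W'(s,t\mid x,x')\,\lambda(t,x)\,\mu(t,x'). \]
Therefore
\[ w'(\sigma)=W'(s,t\mid x,x')\,w'^\circ(\sigma)=W(s,\pi_Ct\mid x,x')\,w^\circ(\pi\sigma)=w(\pi\sigma).\qedhere \]
\end{proof}

Together with Theorem~\ref{thm:necessary}, this proves Theorem~\ref{thm:main}.

\section{Recovering the Graph}\label{sec:graph}
So far the graph has been known in advance. We now take $q_b=q\ge2$ and $q_w=1$, and assume only that the colored arcs are known.

\begin{proposition}\label{prop:pairing}
The boundary function of a face model determines the pairing. Hence two critical graphs carrying spin systems with the same boundary law are related by Y-$\Delta$ motions.
\end{proposition}
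\begin{proof}
The colors of $p$ and $r$ give the parity of $d(p,r)$, and raising $d$ by $2$ multiplies $q_0\cdots q_d$ by $q$. So Theorem~\ref{thm:rank} determines $d$. Take two ends of geodesics. Let $p,p'$ be the arcs just before and after the first, and $r,r'$ those just before and after the second. Then
\[ d(p,r)+d(p',r')-d(p,r')-d(p',r) \]
is $2$ if the ends are paired and $0$ otherwise, as one sees by counting the contribution of each geodesic.
\end{proof}

For resistors, and for Potts systems with $q=2$, nothing more can be said, because every $\Delta$ can be traded for a Y. The situation changes when $q\ge3$. Say that a property holds \emph{generically} if it holds on a Zariski open set of weights that contains a Potts system. Such a property holds for almost every spin system and also for almost every Potts system. Finitely many such properties hold generically at the same time.

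\begin{theorem}\label{thm:graph}
Let $q\ge3$ and let $\Gamma$ be critical. Generically, the boundary law of a $q$-state spin system on $\Gamma$ is not that of any $q$-state spin system on a different critical graph with the same boundary vertices.
\end{theorem}

Graphs are compared here up to isotopy fixing the circle. The point is that triangles can be detected.

\begin{lemma}\label{lem:detect}
Let $q\ge3$. Suppose that the geodesics $g,g'$ starting at the endpoints of an arc $p$ of $M$ cross, but $p$ is not the base of a triangle. Generically, the boundary function $Z$ of a face model on $M$ does not arise from a face model on any $M'$ in which $p$ is the base of a triangle.
\end{lemma}
\begin{proof}
Choose $r$ between the far ends of $g$ and $g'$, so that both separate $p$ from $r$. Let $a,a'$ be the neighbors of $p$, and put $n=d(p,r)$. Suppose that $Z$ arises from such an $M'$. Then $M'$ has the same pairing as $M$, and $Z=W'Z'^\circ$. So $Z$ has a factorization \eqref{eq:factor} with $X=W'$ and $\sum_{t,u}N_{tu}=q_0\cdots q_{n-2}$. We will show that this is generically impossible.

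\emph{Reduction.} Peel from $M$, for as long as possible, digons and triangles whose bases are not among $p,a,a',r$. This never disturbs the parts of $g$ and $g'$ between $p$ and their common crossing, and their far ends stay in the same intervals. So the hypotheses and the number $n$ persist. By \eqref{eq:digon} and \eqref{eq:triangle}, each step applies to the rows a linear map depending only on $x$ and $u$, or to the columns a linear map depending only on $x'$ and $u$. The factorization therefore persists too, with new matrices $L^x,R^{x'}$ and the same middle factor.

At the end, every geodesic separates $p$ from $r$. Otherwise its side away from $p$ and $r$ would miss $a$ and $a'$, and Lemma~\ref{lem:zone} would allow another step. Number the arcs of $I$ by \emph{levels} $1,\dots,n-1$, starting next to $p$, and do the same in $J$. Give $p$ level $0$ and $r$ level $n$.

Fix the states $s,x,x'$ of $p,a,a'$. Let $B(s,x,x')$ be the resulting matrix of values of $Z$, with rows and columns indexed by the states at levels $2,\dots,n$, and block diagonal in the state of $r$. Its size is $q_2\cdots q_n=q_0\cdots q_{n-2}$. Taking the direct sum of our factorizations over $u$ gives
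\begin{equation}\label{eq:square}
B(s,x,x')=L^x\,\Delta(s,x,x')\,R^{x'},
\end{equation}
where all the matrices are square and $\Delta(s,x,x')$ is diagonal with entries $W'(s,t\mid x,x')$.

By Lemma~\ref{lem:peel}, all the remaining crossings can be peeled from $I$. This expresses $Z$ as a product of matrices, one for each crossing, followed by a diagonal matrix. A crossing peeled at level $i$ acts on the state at level $i$, in a way that depends on the states at levels $i\pm1$. The crossings of level $1$ are the corners of the cell containing $p$, so there are at least two. Between two consecutive ones there is a crossing of level $2$, since otherwise two geodesics would cross twice. Mark three crossings with levels $1,2,1$ in this order.

We will test \eqref{eq:square} at special weights. Set all segment weights equal to $1$, and make every unmarked crossing act as the identity. This means $W_v(i,j)=1$ at white levels and $W_v(i,j)=\delta_{ij}$ at black levels. Up to scaling, these are limits of Potts weights. The conditions found below are Zariski open and unaffected by scaling, so it suffices to verify them at such a limit.

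\emph{White $p$.} Here $s$ is trivial and $\Delta$ is scalar. So \eqref{eq:square} is impossible if $B(1,2)$ and $B(2,1)$ are invertible and
\[ B(1,1)B(2,1)^{-1}B(2,2)B(1,2)^{-1} \]
is not scalar. Give the marked crossings coupling $1$. Then $B(x,x')$ is diagonal, with entries
\[ \sum_{m=1}^q(1+\delta_{mx})(1+\delta_{my})(1+\delta_{mx'})=q+3+\delta_{xy}+\delta_{x'y}+\delta_{xx'}+\delta_{xx'y}, \]
where $y$ is the state at level $3$. The product above has entry $(q+7)/(q+4)$ when $y=1$, and $(q+4)^2/(q+3)^2$ when $y=3$. These differ, because $(q+7)(q+3)^2-(q+4)^3=q^2+3q-1$.

\emph{Black $p$.} Here $x,x'$ are trivial. So \eqref{eq:square} is impossible if $B(1)$ is invertible and
\[ B(2)B(1)^{-1}B(3)\ne B(3)B(1)^{-1}B(2). \]
Give the two marked crossings of level $1$ coupling $1$. Give the one of level $2$ the matrix $\Id+\varepsilon E$, where every entry of $E$ is $1$. Then $B(s)$ acts only at level $2$, by the symmetric matrix
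\[ A_s=D_s(\Id+\varepsilon E)D_s,\qquad D_s=\diag_y(1+\delta_{sy}). \]
It suffices to show that $A_2A_1^{-1}A_3$ is not symmetric. Its derivative at $\varepsilon=0$ has $(2,3)$ entry $8-16+8=0$ and $(3,2)$ entry $2-1+2=3$. So it is not symmetric for small $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
We prove the statement for face models, by induction. Suppose a face model on $M$ has the same boundary function as one on $M'$. By Proposition~\ref{prop:pairing} the pairings agree. If $M'$ has no crossings, then $M=M'$. Otherwise $M'$ has a digon or a triangle, with base $p$.

A digon is just a pair of adjacent ends that are paired, so in the first case $M$ has the same digon. Peel both. As in \S\ref{sec:recovery}, we can rescale a segment weight on $M'^\circ$ to make the boundary functions agree.

In the second case, Lemma~\ref{lem:detect} shows that generically $p$ is the base of a triangle of $M$ too. Peel both. Apply Lemma~\ref{lem:gauge} with $M_1=M'^\circ$ and $M_2=M^\circ$. It shows that $Z^\circ$ is the boundary function of a face model on $M'^\circ$.

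In both cases the weights on $M^\circ$ are among the original weights on $M$. By induction, generically $M^\circ=M'^\circ$, and so $M=M'$. Only finitely many arcs and orders of peeling can occur, so only finitely many generic conditions have been used.
\end{proof}

\section{Applications}\label{sec:applications}
\subsection{Lattices in higher dimensions}
Since $q$ is arbitrary, a whole column of spins can be treated as one spin. This takes us outside the planar setting. Products of this kind were studied for resistors by Jekel \cite{Jekel}.

\begin{theorem}\label{thm:product}
Let $\Gamma$ be a critical circular planar graph and $H$ any finite connected simple graph. The Cartesian product $\Gamma\,\square\,H$, with boundary $\partial\Gamma\times V(H)$, is strongly $q$-recoverable for every $q\ge2$.
\end{theorem}
\begin{proof}
Regard the spins above each vertex of $\Gamma$ as one spin with values in $[q]^{V(H)}$. The interactions within a column become part of $f_v$. An edge $e$ of $\Gamma$ receives the matrix $\bigotimes_{h}W_{e,h}$, which is positive and invertible. By Theorem~\ref{thm:main}, two systems with the same boundary law differ by permutations $\pi_v$ of $[q]^{V(H)}$. It remains to show that each $\pi_v$ acts coordinate by coordinate.

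This is true at the boundary. Suppose it is true at $u$, and let $e=uv$ be an edge. After relabelling we may assume that $\pi_u$ is the identity. Then \eqref{eq:edge} reads
\[ \prod_hW'_{e,h}(x_h,y_h)=\lambda(x)\mu(y)\prod_hW_{e,h}\bigl(x_h,(\pi_vy)_h\bigr). \]
Let only $x_h$ vary. We see that $y_h$ determines column $(\pi_vy)_h$ of $W_{e,h}$ up to a scalar. Distinct columns of an invertible matrix are not proportional, so $(\pi_vy)_h$ depends only on $y_h$. Since $\Gamma$ is connected, the claim follows.
\end{proof}

A square grid whose perimeter vertices form the boundary is critical, because its geodesics are straight diagonal lines. Taking $H$ to be a box of dimension $d-2$ gives the following.

\begin{corollary}
For $d\ge2$, a $q$-state spin system on the box $[m]^d\subset\mathbb Z^d$ is determined up to equivalence by the joint law of the spins on the four faces $x_1\in\{1,m\}$ and $x_2\in\{1,m\}$.
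\end{corollary}

\subsection{Tensor networks}
One can also put the states on the segments. A \emph{tensor network} on $M$ has a tensor in $(\mathbb C^D)^{\otimes4}$ at each crossing, and an invertible $D\times D$ matrix on each geodesic without crossings. We require each tensor to be an invertible $D^2\times D^2$ matrix for both ways of splitting its four indices into adjacent pairs. Contracting along the segments gives the \emph{boundary tensor} $T$, with one index for each end of a geodesic. A \emph{gauge transformation} inserts a product $AA^{-1}$ on each segment joining two crossings, and absorbs one factor into each of the two tensors.

The uniqueness theorem of \cite{Molnar} concerns networks with observable indices throughout the interior. Here there are none.

\begin{theorem}
If two tensor networks on a critical medial graph have proportional boundary tensors, then they differ by a gauge transformation and by rescaling individual tensors and matrices.
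\end{theorem}
\begin{proof}
Peeling a digon removes a fixed nonzero tensor factor from $T$. Peeling a triangle gives $T=WT^\circ$, with $W$ an invertible matrix acting on two neighboring indices. A geodesic that loses its last crossing receives the identity matrix. The induction of Theorem~\ref{thm:rank} now shows that $T$, viewed as a matrix from the ends in $I$ to those in $J$, has rank $D^{d(p,r)}$.

We prove the theorem by induction. The cases of a digon and of no crossings are immediate, since the factors of a nonzero tensor product are determined up to scalars. For a triangle with base $p$, we may assume that $T'^\circ=XT^\circ$ with $X=(W')^{-1}W$. Choose $r,a,a'$ in $M^\circ$ as in \eqref{eq:three}, and put $N=D^{d(p,r)}$. Let $x,x'$ be the indices at the endpoints of $p$, and let $\alpha,\beta$ be the other indices in $I,J$. Factor
\[ T^\circ(x,\alpha;x',\beta)=\sum_{k=1}^NL(\alpha;x,k)\,R(x',k;\beta). \]
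The ranks at $(a,r)$ and $(a',r)$ are both $DN$. So $L$ is injective as a matrix with columns $(x,k)$, and $R$ is surjective as a matrix with rows $(x',k)$. The matrix of $XT^\circ$ at $(p,r)$ is
\[ (\Id_D\otimes L)(\widetilde X\otimes\Id_N)(\Id_D\otimes R),\qquad \widetilde X(y,x;y',x')=X(y,y';x,x'). \]
It has rank $N$, so $\widetilde X$ has rank one. That is, $X=A\otimes A'$ with $A,A'$ invertible.

Absorb $A$ and $A'$ into the first network on $M^\circ$, and apply the inductive hypothesis. Since $W=W'(A\otimes A')$, the matrices $A,A'$ extend the resulting gauge transformation to the two segments leading away from the triangle. If such a segment runs straight to the circle, it is a geodesic of $M^\circ$ without crossings. The inductive hypothesis then says that the corresponding matrix is scalar.
\end{proof}

For example, a brickwork circuit on a line of $n$ qudits is a critical medial graph as long as its depth is at most $n$. Almost every two-qudit unitary gate meets our invertibility condition, as does every dual-unitary gate \cite{BKP}. Among circuits of this shape built from such gates, the total unitary therefore determines every gate up to gauge.

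\section{Closing Remarks}
The class of circular planar graphs that can be recovered from the boundary does not depend on $q$, and is the same as for linear and nonlinear resistors. The sufficiency proof used only the two invertibility conditions at a crossing. In particular, Theorem~\ref{thm:face} also covers complex weights, and four-spin interactions around the squares of a grid.

These are uniqueness theorems for exact data. We have not bounded the number of samples needed for approximate recovery, and the rank argument does not extend as it stands to continuous spins. Theorem~\ref{thm:graph} also leaves out the special weights at which different critical graphs share a boundary law. Lemma~\ref{lem:baxter} produces such coincidences for the Potts model. We do not know whether, for $q\ge3$, every coincidence between critical Potts systems comes from a sequence of star-triangle relations.

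\end{document}
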